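\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{question}{Question}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{Mixed character sums to an arbitrary modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f,g$ be rational functions over $\mathbb Q$, let $\chi$ be a character mod $q$, and put
$$S(\chi,g,f,q)=\sum_{x=1}^{q}\chi(g(x))e_q(f(x)).$$
Let $\Delta\ge2$ denote $\deg f+\deg g$, doubled if $f$ or $g$ is not a polynomial. We prove that if $f$ is nonconstant modulo each prime factor of $q$, then
$$|S(\chi,g,f,q)|\le \exp\big(C\Delta^{3/4}\log^{1/4}\Delta\big)\,q^{1-\frac1\Delta},$$
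with $C$ absolute. The main step is a bound for mixed sums mod $p$ that remains nontrivial for degrees up to a constant multiple of $p$, whereas Weil's bound is trivial beyond $\sqrt p$. We also answer a question of Cochrane and Granville on degenerate sums.
\end{abstract}
\maketitle

\section{Introduction}

Hua \cite{hua} proved that a polynomial $f$ of degree $d$, nonconstant modulo every prime factor of $q$, satisfies
\begin{equation}\label{hua}
\Big|\sum_{x=1}^q e_q(f(x))\Big|\le C(d)\,q^{1-\frac1d},\qquad e_q(x)=e^{2\pi ix/q}.
\end{equation}
The exponent is sharp, so later work has concerned $C(d)$. Chen \cite{chen} obtained $C(d)=e^{O(d)}$ and Stechkin \cite{stechkin} obtained $\exp(d+O(d/\log d))$. Cochrane \cite{cochrane} has recently refined the secondary terms in the exponent. The main term $d$ comes from the primes up to about $d^2$. For these Weil's bound is trivial, and each is allowed to contribute a factor $p^{1/d}$.

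Our subject is the more general sum
\begin{equation}\label{sum}
S(\chi,g,f,q)=\sum_{x=1}^q\chi(g(x))e_q(f(x)).
\end{equation}
Here $\chi$ is a character mod $q$, the functions $f=f_+/f_-$ and $g=g_+/g_-$ are written in lowest terms over $\mathbb Z$, and $x$ is omitted unless $f_-(x)g_+(x)g_-(x)$ is prime to $q$. Write $\deg f=\max\{\deg f_+,\deg f_-\}$, and let $\deg_pf$ be the degree of the reduction of $f$ mod $p$. Following Cochrane and Granville \cite{cg}, put
$$D=\deg f+\mathcal Z(f_-g_+g_-),\qquad
\Delta=\begin{cases}\deg f+\deg g,&\text{for polynomial $f,g$,}\\ 2\deg f+2\deg g,&\text{otherwise,}\end{cases}$$
where $\mathcal Z$ counts distinct complex zeros. Thus $D\le\Delta$.

A sum mod $p^m$ is \emph{non-degenerate} in each of the following cases:
\begin{itemize}
\item $\deg_pf\ge1$;
\item $m\ge2$, $\deg_pg\ge1$ and $\chi$ is primitive;
\item $m=1$ and $g$ mod $p$ is not a constant times an $r$th power, where $r$ is the order of $\chi$.
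\end{itemize}
For such sums it is shown in \cite[Corollary 1.1]{cg} that $|S|\le 3^{4/3}p^{m(1-1/\Delta)}$, with a slightly larger constant when $p=2$. Multiplying these bounds loses a constant factor at every prime dividing $q$. Our main theorem has a constant that is independent of $q$ and subexponential in the degree. We call \eqref{sum} non-degenerate if it is so modulo each $p^m\|q$.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Suppose that $\Delta\ge2$, that $S(\chi,g,f,q)$ is non-degenerate, and that $\deg_pf\ge1$ for each prime $p$ dividing $q$ exactly once. Then
\begin{equation}\label{mainbound}
|S(\chi,g,f,q)|\le\exp\big(C\Delta^{3/4}\log^{1/4}\Delta\big)\,q^{1-\frac1\Delta}.
\end{equation}
If every prime factor of $q$ exceeds $C\Delta^{7/4}\log^{1/4}\Delta$, then $|S(\chi,g,f,q)|\le q^{1-1/\Delta}$.
\end{theorem}

In particular, the theorem covers every non-degenerate sum to a powerful modulus. It rests on the following estimate for primes too small for Weil's bound.

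\begin{theorem}\label{prime}
There is an absolute constant $c>0$ with the following property. Let $d\ge\deg f+\deg g$, let $p\ge10^7d$ be a prime with $\deg_pf\ge1$, and let $\chi$ be a character mod $p$ of order $r$. Put $\rho=\min\{1,p/d^2\}$. Then
\begin{equation}\label{primebound}
|S(\chi,g,f,p)|\le p\Big(1-c\rho^2\max\{\rho,1/r\}^2\Big).
\end{equation}
\end{theorem}

Thus for any fixed $K$, all such sums with $d\le K\sqrt p$ save a constant factor. For comparison, the recent paper \cite[Theorem 5.1]{ckosw} gives $p(1-1/(2d^2))$ for pure polynomial sums with $p>1.0284d$.

The third result, Theorem \ref{degen}, bounds degenerate sums mod $p^m$ with an absolute constant. It answers \cite[Question 3.1]{cg} affirmatively, and with $D$ in place of $\Delta$.

Two matters remain open. First, we do not improve on Weil for purely multiplicative sums to a prime modulus. This is the reason for the last hypothesis of Theorem \ref{main}; see Remark \ref{variants}. Second, we do not determine the true size of the constant. The example $f=X(X-1)\cdots(X-d+1)$, $q=d!$ shows that it is at least $d/e$.

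\begin{question}
Does \eqref{mainbound} hold with a constant $O(\Delta)$?
\end{question}

Theorem \ref{prime} is proved by Stepanov's method \cite{stepanov}, which Heath-Brown and Konyagin \cite{hbk} used to pass Weil's range for monomials. We impose the interpolation conditions through a backward Taylor expansion, a device that also underlies the list decoding algorithm of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{bcpzz}. The contradiction then comes from translating the auxiliary polynomial. Other recent advances over prime fields include Lewko's Szemer\'edi--Trotter theorem \cite{lewko} and the bounds for bilinear character sums in \cite{paley}; neither is used here. Our treatment of prime powers is a version of the critical point recursion of Hua, as developed in \cite{cochrane,cg}.

\section{Notation and background}

All implied constants are absolute. We assume that $f$ and $g$ are not both constant. The valuation $\ord_p$ is extended to rational functions by Gauss's lemma. We may suppose that $p\nmid f_-g_+g_-$ for $p\mid q$, as otherwise the sum is empty. The Chinese remainder theorem gives
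\begin{equation}\label{crt}
S(\chi,g,f,q)=\prod_{p^m\|q}S(\chi_p,g,a_pf,p^m),
\end{equation}
where $\chi=\prod\chi_p$ and the $a_p$ are integers with $p\nmid a_p$.

For a non-degenerate sum with $p>\deg f$ we have the Weil bound
\begin{equation}\label{weil}
|S(\chi,g,f,p)|\le(D-1)\sqrt p;
\end{equation}
see \cite{weil} and \cite[(1.4)]{cg}.

Let $\mathbf e$ be the character of $\mathbb Q_p/\mathbb Z_p$ with $\mathbf e(x/p^m)=e_{p^m}(x)$. For $\chi$ mod $p^m$ fix a positive integer $c_\chi$ such that
\begin{equation}\label{log}
\chi(u)=\mathbf e(c_\chi p^{-m}\log u)
\end{equation}
for all $u\in1+p\mathbb Z_p$, or all $u\in1+4\mathbb Z_2$ when $p=2$. If $\chi$ is primitive we can and do take $p\nmid c_\chi$. Set
$$t=\ord_p(f'+c_\chi g'/g),\qquad \mathcal C=p^{-t}(f'+c_\chi g'/g).$$

The differential $\omega=df+c_\chi\,dg/g$ is nonzero, as one sees from its residues. At each point of $\mathbb P^1$ its pole order exceeds that of $f$ by at most one, and its finite poles are zeros of $f_-g_+g_-$. Hence, counting multiplicity,
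\begin{equation}\label{count}
\omega\text{ has at most $D+1$ poles and at most $D-1$ zeros.}
\end{equation}

\section{Degenerate sums}

Let $q=p^m$. Degenerate sums with $\deg_pg\ge1$ are bounded with an absolute constant in \cite[Theorem 3.1(i)]{cg}. The case left open there is $\deg_pf=\deg_pg=0$.

If the sum is not empty, we may translate so that $p\nmid f_-(0)g_+(0)g_-(0)$. Then
$$H=f-f(0)+c_\chi\log(g/g(0))$$
lies in the $p$-adic completion of $\mathbb Z_p[X,1/(f_-g_+g_-)]$. Put $\ell=\min\{m,\ord_pH\}$.

\begin{theorem}\label{degen}
If $\deg_pf=\deg_pg=0$, then for every integer $d\ge\max\{D,2\}$,
$$|S(\chi,g,f,p^m)|\ll p^{\frac\ell d}\,p^{m(1-\frac1d)}.$$
\end{theorem}

In \cite[Theorem 3.1(ii)]{cg} the constant depends on $d_p=\deg_p(p^{-\ell}H)$, and the general bound given there for $d_p$ grows with $\ell$. We show in Lemma \ref{tlemma} that in fact $d_p\ll D\log 2D$.

\section{Prime moduli}

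For $d\ge2$ define
$$P(d)=C_0\,d^{7/4}\log^{1/4}d,$$
where $C_0$ is a sufficiently large absolute constant. In particular $P(d)\ge10^7d$.

\begin{corollary}\label{primecor}
If $d\ge\max\{\Delta,2\}$, $p\ge P(d)$ and $\deg_pf\ge1$, then $|S(\chi,g,f,p)|\le p^{1-1/d}$.
\end{corollary}

\begin{proof}
For $p\ge16d^2$ this follows from \eqref{weil}. Indeed the case $d=2$ is immediate, and $(d-1)^{2d/(d-2)}\le16d^2$ for $d\ge3$.

For $P(d)\le p<16d^2$ we have $\rho\ge p/(16d^2)$ and $\log p\le6\log d$. Hence
$$c\rho^4\ge c\,(C_0/16)^4\,\frac{\log d}d\ge\frac{\log p}d,$$
and Theorem \ref{prime} gives the result.
\end{proof}

\section{Main results on prime power moduli}

To multiply over many primes we need local constants close to $1$. Put $\lambda_2=64$, and $\lambda_p=p^{8/p}$ for odd $p$. The next theorem holds whether or not the sum is degenerate. Bounds of this kind for pure polynomial sums appear in \cite{cochrane}.

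\begin{theorem}\label{local}
Let $d\ge\max\{D,2\}$ be an integer.

i) For every prime power $p^m$,
$$|S(\chi,g,f,p^m)|\le\lambda_p\,p^{\frac{t+2}d}p^{m(1-\frac1d)}.$$

ii) If $p\ge P(d)$ and $m\ge t+2$, then
$$|S(\chi,g,f,p^m)|\le p^{\frac td}p^{m(1-\frac1d)}.$$
\end{theorem}

\section{Upper bounds for $t$}

Parts (i) and (ii) below are contained in \cite[Corollary 6.2]{cg}. We prove them again because they come from the same expansion as (iii).

\begin{lemma}\label{tlemma}
i) If $\deg_pf\ge1$, then $p^t\le\deg f$.

ii) If $\deg_pg\ge1$ and $p\nmid c_\chi$, then $p^t\le\deg g$.

iii) In the setting of Theorem \ref{degen}, if $\ell<m$, then $t\ge\ell$ and
$$p^{t-\ell}\le d_p\ll D\log2D.$$
\end{lemma}

\begin{proof}
Let $R$ be the ring of Witt vectors of $\overline{\mathbb F}_p$. For $a\in\mathbb P^1(\overline{\mathbb F}_p)$ put $z=X-\tilde a$, where $\tilde a\in R$ lifts $a$, or $z=1/X$ if $a=\infty$. Let $\mathcal E$ be the $p$-adic completion of $R((z))$. Rational functions with $\ord_p\ge0$ expand in $\mathcal E$, compatibly with differentiation and reduction mod $p$. Write
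$$\omega=\Omega\,dz,\qquad\Omega=\sum_{k\in\mathbb Z}b_kz^{-k-1}.$$
Every $b_k$ is divisible by $p^t$.

Let $v$ be the order at $a$ of $g$ mod $p$. Then $g=z^v\gamma\,(1+p\eta)$ with $\gamma\in R[[z]]^\times$ and $\eta\in\mathcal E$. Hence
$$\Omega=\frac{c_\chi v}z+c_\chi\frac{\gamma'}\gamma+\frac d{dz}\big(f+c_\chi\log(1+p\eta)\big),$$
and the logarithm is divisible by $p$. If $f$ mod $p$ has a pole of order $k$ at $a$, then $b_k$ is $k$ times a unit. So $p^t\mid k$, which proves (i). Also $b_0=c_\chi v$, and choosing $a$ with $v\ne0$ proves (ii).

For (iii), let $n=n_a$ be the number of poles of $\omega$ in the disc $|z|<1$, counted with multiplicity. By Weierstrass preparation there is a monic $W\in R[z]$ of degree $n$ with $W\equiv z^n$ mod $p$ and $W\Omega\in R[[z]]$. If $n=0$, then $b_k=0$ for all $k\ge0$. If $n\ge1$, comparing coefficients of negative powers of $z$ gives
$$b_k\in pRb_{k-1}+\dots+pRb_{k-n}\qquad(k\ge n).$$
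By induction,
\begin{equation}\label{decay}
\ord_pb_k\ge t+\lfloor k/n\rfloor\qquad(k\ge0).
\end{equation}

Now $\omega=dH$, so $t\ge\ell$. The reduction of $p^{-\ell}H$ is a nonzero rational function vanishing at $0$, so it has a pole. Suppose it has a pole of order $k$ at $a$. Then $\ord_pb_k=\ell+\ord_pk$. Thus $n_a\ge1$, and \eqref{decay} gives
$$\ord_pk\ge t-\ell+\lfloor k/n_a\rfloor.$$
It follows that $p^{t-\ell}\le k\le d_p$. It also follows that $k<n_a(1+\log_2k)$, whence $k\ll n_a\log2n_a$. Summing over the poles and using \eqref{count} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{prime}}

In this section $f$ and $g$ are reduced mod $p$ and written in lowest terms over $\mathbb F_p$. Put
$$n=\deg f\ge1,\qquad s=(p-1)/r,\qquad w=f_-^2g_+g_-,$$
so that $\deg w\le2d$. Let $\mu_r$ be the group of $r$th roots of unity in $\mathbb F_p$. The group $\mathbb F_p\times\mu_r$ is cyclic of order $pr$. Fix a generator $(a,\zeta)$.

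\begin{proposition}\label{arc}
Let $B\ge0$, $1\le U\le p$ and $1\le V\le r$ be integers such that
$$UV\ge80(B+1),\qquad L:=\Big\lceil\frac{(U+s(V-1))d}p\Big\rceil\le\frac p{4000d}.$$
For $j_0\in\mathbb Z$, let $E$ be the set of $\alpha\in\mathbb F_p$ such that $w(\alpha)\ne0$ and
$$(f(\alpha),g(\alpha)^s)=(j_\alpha a,\zeta^{j_\alpha})$$
for some integer $j_\alpha$ with $|j_\alpha-j_0|\le B$. Then $|E|<3p/4$.
\end{proposition}

\begin{proof}
Suppose that $|E|\ge3p/4$. Put $M=8L$, $A=3dM$ and $N=\lfloor p/n\rfloor$. Then $M\le p$, $A+d\le p$ and $p/2<nN\le p$.

Define three subspaces of $\mathbb F_p[X,T,Y,Z]$ by the following strict upper bounds on the degrees:
$$\begin{array}{c|cccc}
&X&T&Y&Z\\ \hline
\mathcal V_1&A&L&U&V\\
\mathcal W&n&L&N&1\\
\mathcal V&A+d&2L&U+N&V
\end{array}$$
Thus $\mathcal V$ contains $\mathcal V_1$ and $\mathcal W\mathcal V_1$. For a polynomial $Q$ and an integer $j$, put
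$$Q[j]=Q\big(X,\,X-X^p,\,f(X)+ja,\,\zeta^jg(X)^s\big)\in\mathbb F_p(X).$$
We shall obtain incompatible bounds for the rank of the $\mathbb F_p$-linear map
$$\Phi:\mathcal V\to\mathbb F_p(X)^{2B+1},\qquad Q\mapsto(Q[j])_{|j|\le B}.$$

\smallskip
\emph{Step 1: the upper bound.} Let $\mathcal R$ be the ring of formal series
$$\sum_{i\ge0}P_i(X)w^{-i}T^i,\qquad P_i\in\mathbb F_p[X],\quad\deg P_i\le3di.$$
An element of $\mathcal R$ with constant term $1$ is invertible in $\mathcal R$. For $h=f_-,g_+,g_-$, the quotient $h(X-T)/h(X)$ is such an element. Hence $\mathcal R$ contains
$$\theta=\big(g(X)/g(X-T)\big)^s.$$
It also contains
$$\phi=f(X)-f(X-T)=\frac{f_+(X)f_-(X-T)-f_+(X-T)f_-(X)}{f_-(X)^2}\cdot\frac{f_-(X)}{f_-(X-T)}.$$
Indeed the first factor has no constant term, and $w^i$ times its coefficient of $T^i$ is a polynomial of degree at most $n+2di$.

Impose on $Q\in\mathcal V$ the conditions
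\begin{equation}\label{conditions}
Q(X,T,ja+\phi,\zeta^j\theta)\equiv0\pmod{T^M}\qquad(|j-j_0|\le2B).
\end{equation}
After multiplication by $w^M$, each of the first $M$ coefficients on the left is a polynomial in $X$ of degree less than $A+d+3dM\le7dM$. So \eqref{conditions} amounts to at most $7dM^2(4B+1)$ linear equations.

We claim that these equations force $\Phi(Q)=0$. Let $|j|\le B$ and $\alpha\in E$. The coefficients of $\phi$ and $\theta$ are regular at $\alpha$, so we may substitute $T=X-X^p$ in $\mathbb F_p[[X-\alpha]]$. Then $X-T=X^p\equiv\alpha$ modulo $(X-\alpha)^p$. To this modulus we therefore have
$$f(X)+ja\equiv(j+j_\alpha)a+\phi,\qquad\zeta^jg(X)^s\equiv\zeta^{j+j_\alpha}\theta.$$
By \eqref{conditions}, $Q[j]$ vanishes to order at least $M$ at $\alpha$. Thus the polynomial $f_-^{U+N}g_-^{s(V-1)}Q[j]$ has at least $M|E|\ge6Lp$ zeros, counted with multiplicity. Its degree is at most
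$$(A+d)+2Lp+nN+(U+s(V-1))d\le2p+3Lp\le5Lp.$$
It is therefore zero, as claimed. Consequently
\begin{equation}\label{upper}
\operatorname{rank}\Phi\le7dM^2(4B+1)<1792\,(B+1)dL^2.
\end{equation}

\smallskip
\emph{Step 2: a triangular family.} We have
$$\dim\mathcal V_1=ALUV\ge1920\,(B+1)dL^2.$$
By \eqref{upper} there is a nonzero $Q\in\mathcal V_1$ with $Q[j]=0$ for $|j|\le B$.

The polynomials $X^i(X-X^p)^l$ with $0\le i<p$ have distinct degrees. So $Q(X,X-X^p,Y,Z)$ is a nonzero polynomial in $Y,Z$ over $\mathbb F_p(X)$, of degrees less than $p$ and $r$ respectively. As $j$ varies, the points $(f+ja,\zeta^jg^s)$ fill out a $p\times r$ grid. Hence $Q[j]\ne0$ for some $j$.

The sequence $Q[j]$ is periodic, so there is a least $j^*>B$ with $Q[j^*]\ne0$. For $0\le i\le B$ define
$$Q_i=Q\big(X,T,Y+(j^*-i)a,\zeta^{j^*-i}Z\big)\in\mathcal V_1.$$
Then $Q_i[j]=Q[j^*+j-i]$, and so
\begin{equation}\label{triangular}
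Q_i[i]\ne0,\qquad Q_i[j]=0\quad(0\le j<i).
\end{equation}

\smallskip
\emph{Step 3: the lower bound.} For each $j$, the map $W\mapsto W[j]$ is injective on $\mathcal W$. To see this, note that $1,X,\dots,X^{n-1}$ is a basis of $\mathbb F_p(X)$ over $\mathbb F_p(f)$. The polynomials
$$f_-^{N-1}X^i(f+ja)^u\qquad(0\le i<n,\ 0\le u<N)$$
are therefore linearly independent. Their degrees are less than $nN\le p$, so their products with the powers of $X-X^p$ are also linearly independent.

Now let $W_0,\dots,W_B\in\mathcal W$ be not all zero, and let $j$ be least with $W_j\ne0$. By \eqref{triangular},
$$\Big(\sum_iW_iQ_i\Big)[j]=W_j[j]\,Q_j[j]\ne0.$$
Thus $(W_i)\mapsto\Phi(\sum W_iQ_i)$ is injective, and
$$\operatorname{rank}\Phi\ge(B+1)nNL>(B+1)pL/2.$$
With \eqref{upper} this gives $p<3584\,dL$, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}]
There is a faithful character $\chi'$ of $\mu_r$ with $\chi(b)=\chi'(b^s)$. Choose the generator so that $e_p(a)\chi'(\zeta)=e_{pr}(1)$. Put
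$$\beta=\rho/16000,\quad U=\lfloor\beta p\rfloor,\quad V=\lceil\beta r\rceil,\quad B+1=\lfloor UV/80\rfloor.$$
Since $p\ge10^7d$, we have $U\ge\beta p/2\ge80$ and
$$L\le2\beta d+1\le\frac p{8000d}+1\le\frac p{4000d}.$$
So Proposition \ref{arc} applies. Moreover $\eta=(B+1)/(pr)$ satisfies
$$\tfrac1{320}\,\beta\max\{\beta,1/r\}\le\eta\le\tfrac1{80}.$$

Write $S(\chi,g,f,p)=|S|e^{2\pi i\xi/(pr)}$, and let $j_0$ be an integer nearest to $\xi$. For $\alpha\notin E$, the corresponding term of the sum is either absent or makes an angle of at least $2\pi(B+\frac12)/(pr)\ge\pi\eta$ with $e^{2\pi i\xi/(pr)}$. There are more than $p/4$ such $\alpha$. Therefore
$$|S|\le p-\tfrac p4(1-\cos\pi\eta)\le p\,(1-\eta^2/2),$$
which proves \eqref{primebound}.
\end{proof}

\section{Proof of Theorem \ref{local}}

Let $\mu$ and $\nu\ge1$ be integers. We say that $\Psi:\mathbb Z_p\to\mathbb C$ has \emph{type} $(\mu,\nu)$ if two conditions hold. First, on each class $\alpha+p\mathbb Z_p$, either $\Psi$ vanishes or
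$$\Psi(\alpha+z)=u_\alpha\,\mathbf e\Big(p^{-\mu}\int_0^zC_\alpha\Big),\qquad|u_\alpha|=1,\quad C_\alpha\in\mathbb Z_p[[Z]],$$
where the integral is taken term by term. Second, the orders $\nu_\alpha$ at $Z=0$ of the series $C_\alpha$ mod $p$ satisfy $\sum\nu_\alpha\le\nu$.

Let $I(\Psi)$ be the mean value of $\Psi$ on $\mathbb Z_p$, and put $\Psi_\alpha(y)=\Psi(\alpha+py)$. Then $I(\Psi)=p^{-1}\sum_\alpha I(\Psi_\alpha)$.

\begin{lemma}\label{step}
Let $\Psi$ have type $(\mu,\nu)$, with $\mu\ge2$ if $p$ is odd and $\mu\ge3$ if $p=2$. If $\nu_\alpha=0$, then $I(\Psi_\alpha)=0$. If $\nu_\alpha\ge1$, then $\Psi_\alpha$ has type $(\mu-\sigma_\alpha-1,\sigma_\alpha)$ for some $1\le\sigma_\alpha\le\nu_\alpha$.
\end{lemma}

\begin{proof}
Write $C_\alpha=\sum c_jZ^j$. For $j\ge2$ we have $j(\mu-1)-\ord_pj\ge\mu$. So Taylor's formula gives
$$\Psi(x+p^{\mu-1})=\Psi(x)\,\mathbf e(c_0/p)\qquad(x\in\alpha+p\mathbb Z_p).$$
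This proves the first assertion.

If $\nu_\alpha\ge1$, put $\sigma=\min_j(j+\ord_pc_j)$, so that $1\le\sigma\le\nu_\alpha$. The series $C^*(Y)=p^{-\sigma}C_\alpha(pY)$ has integral coefficients tending to zero, and it reduces to a nonzero polynomial of degree at most $\sigma$. Also
\begin{equation}\label{rescale}
\Psi_\alpha(y)=u_\alpha\,\mathbf e\Big(p^{\sigma+1-\mu}\int_0^yC^*\Big).
\end{equation}
Expanding $C^*$ about each residue class proves the second assertion.
\end{proof}

\begin{lemma}\label{convex}
Let $A>0$, and let $\sigma_i$ be positive integers with $\sum\sigma_i\le\nu$. The inequality
$$\sum_i\min\{1,\Lambda e^{-A/(\sigma_i+1)}\}\le\Lambda e^{-A/(\nu+1)}$$
holds in each of the following cases:

a) $\Lambda\ge\max\{e^2,4\nu\}$;

b) $\Lambda=p^{1+8/p}$ and the right side is at most $p$.
\end{lemma}

\begin{proof}
In case (b) we have $\Lambda\ge p+8\log p\ge\max\{e^2,p+4\}$. So $\log\Lambda\ge2$ in both cases.

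Put $\tau=A/\log\Lambda-1$ and $h(\sigma)=\sigma^{-1}\min\{1,\Lambda e^{-A/(\sigma+1)}\}$. The function $h$ is nondecreasing on $[1,\tau]$, because there its logarithmic derivative is
$$\frac A{(\sigma+1)^2}-\frac1\sigma\ge\frac2{\sigma+1}-\frac1\sigma\ge0.$$
Beyond $\tau$ it equals $1/\sigma$. If $\nu\le\tau$, the sum is thus at most $\nu h(\nu)$, as required.

Otherwise put $\sigma^*=\max\{1,\tau\}\le\nu$. The sum is at most $\nu/\sigma^*$, and the right side is at least $\Lambda^{(\nu-\sigma^*)/(\nu+1)}$. It suffices to prove $\psi(\sigma^*)\ge0$, where
$$\psi(\sigma)=\log\frac\sigma\nu+\frac{\nu-\sigma}{\nu+1}\log\Lambda.$$
As $\psi$ is concave and $\psi(\nu)=0$, we need only find one point of $[1,\sigma^*]$ at which $\psi\ge0$.

In case (a) the point $1$ serves, because $\nu^{(\nu+1)/(\nu-1)}\le4\nu$ for $\nu\ge2$.

In case (b) put $\epsilon=8/(p+8)$, so that $\Lambda^{1-\epsilon}=p$. The hypothesis says that $\tau\ge\sigma_0:=\epsilon(\nu+1)-1$. If $\sigma_0\ge1$, then
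$$\nu/\sigma_0\le2/\epsilon-1=(p+4)/4\le p,$$
so $\psi(\sigma_0)\ge0$. If $\sigma_0<1$, then $4\nu<p+4\le\Lambda$ and case (a) applies.
\end{proof}

\begin{proposition}\label{types}
Let $\Psi$ have type $(\mu,\nu)$.

i) We have $|I(\Psi)|\le p^{8/p}\,p^{-(\mu-2)/(\nu+1)}$.

ii) If $\mu\ge2$ and $p\ge P(\nu+1)$, then $|I(\Psi)|\le p^{-\mu/(\nu+1)}$.
\end{proposition}

\begin{proof}
Both parts are proved by induction on $\mu$.

(i) We may suppose that the asserted bound is less than $1$, so that $\mu\ge3$. Lemma \ref{step} and the induction hypothesis give
$$p\,|I(\Psi)|\le\sum_{\nu_\alpha\ge1}\min\big\{1,\ p^{1+8/p}p^{-(\mu-2)/(\sigma_\alpha+1)}\big\}.$$
Now apply Lemma \ref{convex}(b) with $A=(\mu-2)\log p$.

(ii) Let $\nu_\alpha\ge1$, $\sigma=\sigma_\alpha$ and $\mu'=\mu-\sigma-1$. We claim that
$$|I(\Psi_\alpha)|\le p^{-\mu'/(\sigma+1)}.$$
This is trivial for $\mu'\le0$, and it is the induction hypothesis for $\mu'\ge2$. For $\mu'=1$, consider
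$$\int_0^yC^*=\sum_{j\ge0}\frac{c_jp^{j-\sigma}}{j+1}\,y^{j+1}.$$
Since $p\ge\sigma+3$, the terms with $j>\sigma$ are divisible by $p$. The remaining terms are integral and form a nonconstant polynomial mod $p$ of degree at most $\sigma+1$. The claim now follows from \eqref{rescale} and Corollary \ref{primecor}, taken with $g=1$.

Lemma \ref{convex}(a), with $\Lambda=p$ and $A=\mu\log p$, completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Put $\Psi(x)=\chi(g(x))\mathbf e(f(x)/p^m)$ when $p\nmid f_-(x)g_+(x)g_-(x)$, and $\Psi(x)=0$ otherwise. Then $S=p^mI(\Psi)$.

At each $\alpha$ with $\Psi(\alpha)\ne0$ we have $\mathcal C(\alpha+Z)\in\mathbb Z_p[[Z]]$. The numerator of $\mathcal C$ is nonzero mod $p$ and has degree at most $d-1$, by \eqref{count}. For odd $p$, \eqref{log} therefore shows that $\Psi$ has type $(m-t,d-1)$. Both parts now follow from Proposition \ref{types}.

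For $p=2$ only (i) is at issue, and we use classes mod $4$. Write $\mathcal C(\alpha+Z)=\sum c_jZ^j$ and $\sigma=\min_j(2j+\ord_2c_j)\le2(d-1)$. The series $2^{-\sigma}\mathcal C(\alpha+4Y)$ reduces to a nonzero polynomial of degree at most $d-1$. So $y\mapsto\Psi(\alpha+4y)$ has type $(m-t-2-\sigma,d-1)$. By Proposition \ref{types}(i), its mean has modulus at most
$$16\cdot2^{-(m-t-2d-2)/d}=64\cdot2^{-(m-t-2)/d}.$$
Averaging over $\alpha$ mod $4$ gives (i).
\end{proof}

\section{Proof of Theorem \ref{main}}

Consider the factors in \eqref{crt}. Let $t_p$ be the value of $t$ for the factor at $p$, and let $R_p$ be the modulus of that factor divided by $p^{m(1-1/\Delta)}$. Lemma \ref{tlemma}(i),(ii) gives $p^{t_p}\le\Delta$.

If $p\ge P(\Delta)$, then $t_p=0$ and $R_p\le1$. This follows from Corollary \ref{primecor} when $m=1$, and from Theorem \ref{local}(ii) when $m\ge2$. The second assertion of the theorem is thus proved.

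For the other primes we use Theorem \ref{local}(i) with the estimates of Chebyshev and Mertens:
\begin{align*}
\log\prod_{p\mid q}R_p&\le\sum_{p<P(\Delta)}\Big(\log\lambda_p+\frac{2\log p}\Delta\Big)+\sum_{p\le\Delta}\frac{\log\Delta}\Delta\\
&\ll\log P(\Delta)+\frac{P(\Delta)}\Delta+1\ \ll\ \Delta^{3/4}\log^{1/4}\Delta.
\end{align*}
This proves \eqref{mainbound}. \qed

\begin{remark}\label{variants}
i) Suppose that $\chi_p$ has order at most $r$ for every prime $p$ dividing $q$ exactly once. Using the term $1/r$ in \eqref{primebound}, the same proof runs with $P(d)=C_0\,r\,d^{3/2}\log^{1/2}d$. It gives the constant $\exp(Cr\sqrt{\Delta\log\Delta})$. One may take $r=1$ when $q$ is powerful, and also in \eqref{hua}.

ii) If the last hypothesis of Theorem \ref{main} is dropped, \eqref{mainbound} holds with an extra factor $q_0^{1/\Delta}$. Here $q_0$ is the product of the primes $p<16\Delta^2$ that divide $q$ exactly once and have $\deg_pf=0$. One uses the trivial bound for these primes and \eqref{weil} for larger ones.
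\end{remark}

\section{Proof of Theorem \ref{degen}}

The bound is trivial when $\ell=m$, so let $\ell<m$. By Lemma \ref{tlemma}(iii),
$$1\le p^{t-\ell}\le d_p\ll d\log2d.$$
Fix a sufficiently large absolute constant $K$.

If $p\le K^d$, then Theorem \ref{local}(i) gives
$$|S|\le64K^2d_p^{1/d}\,p^{\frac\ell d}p^{m(1-\frac1d)},$$
and $d_p^{1/d}\ll1$.

Suppose that $p>K^d$. Then $p\ge P(d)$ and $p>d_p$, so $t=\ell$. If $m\ge\ell+2$, the result is Theorem \ref{local}(ii).

There remains the case $m=\ell+1$. By \eqref{log}, each term of $S$ is a fixed number of modulus one times $e_p(p^{-\ell}H(x))$. The reduction of $p^{-\ell}H$ is nonconstant of degree $d_p<p$, and at most $D$ classes mod $p$ are omitted from the sum. Hence \eqref{weil} gives
$$|S|\le p^{m-1}\big(2d_p\sqrt p+D\big)\ll(d\log2d)\,p^{m-\frac12}.$$
This is $O(p^{m-1/d})$. For $d=2$ that is clear, and for $d\ge3$ we have $p^{1/2-1/d}\ge K^{d/6}\gg d\log2d$. Since $m-1/d=\ell/d+m(1-1/d)$, the proof is complete. \qed

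\begin{thebibliography}{99}

\bibitem{bcpzz} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang and K. Z. Zheng, \emph{Algorithmic list decoding of Reed--Solomon codes up to capacity}, arXiv:2609.08005.

\bibitem{chen} J. R. Chen, \emph{On Professor Hua's estimate of exponential sums}, Sci. Sinica 20 (1977), 711--719.

\bibitem{cochrane} T. Cochrane, \emph{Exponential sum bound of Mordell and Hua}, Acta Arith. 218 (2025), 137--174.

\bibitem{cg} T. Cochrane and A. Granville, \emph{Mixed character sums modulo prime powers}, arXiv preprint, April 2026.

\bibitem{ckosw} T. Cochrane, K. Kydoniatis, M. Ostergaard, C. Spencer and K. Wilson, \emph{Solutions to the polynomial congruence $f_1(x_1)+\cdots+f_n(x_n)\equiv c$ mod $q$ with restricted variables}, arXiv:2612.04109.

\bibitem{hbk} D. R. Heath-Brown and S. V. Konyagin, \emph{New bounds for Gauss sums derived from $k$th powers, and for Heilbronn's exponential sum}, Q. J. Math. 51 (2000), 221--235.

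\bibitem{hua} L.-K. Hua, \emph{On an exponential sum}, J. Chinese Math. Soc. 2 (1940), 301--312.

\bibitem{lewko} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{stechkin} S. B. Stechkin, \emph{An estimate of a complete rational trigonometric sum}, Trudy Mat. Inst. Steklov. 143 (1977), 188--207.

\bibitem{stepanov} S. A. Stepanov, \emph{The number of points of a hyperelliptic curve over a finite prime field}, Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969), 1171--1181.

\bibitem{weil} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. 34 (1948), 204--207.

\bibitem{paley} \emph{Breaking the square-root barrier for Paley cliques and bilinear character sums}, arXiv:2612.36673.

\end{thebibliography}
\end{document}
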